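\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
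\newcommand{\Col}{\mathrm{Col}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{A proof of the rank one $p$-adic Stark conjecture for quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ferrara conjectured that the $p$-adic $L$-function of a weight one theta series has values at $s=0$ given by $p$-adic logarithms of units. He proved this for imaginary quadratic fields in which $p$ splits. We prove it for imaginary quadratic fields whether $p$ is split or inert. For real quadratic fields, again with $p$ split or inert, we deduce it from the complex Stark conjecture, a proof of which has been announced by Radchenko and Wheeler. In all cases the units are the Stark units. We obtain this by constructing the overconvergent modular symbol of the theta series out of Stark units.
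\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a quadratic field and let
$$\chi:G_F\longrightarrow\Qb^\times$$
be a ray class character, of conductor $\mathfrak f$, whose induction $\rho$ to $G_\Q$ is odd and irreducible. Throughout, $p$ is an odd prime, $\Qb$ is a subfield of $\C$, and $\iota_p:\Qb\to\C_p$ is an embedding, which induces a prime $\p$ of $F$. If $F$ is real then $\chi$ has mixed signature, and we take it to be unramified at the place given by $F\subset\R$. Let $f=\sum a_nq^n$ be the weight one newform attached to $\rho$, with level $N$ and character $\varepsilon_f$. We assume that $p\nmid N$ and that the roots $\alpha,\beta$ of $x^2-a_px+\varepsilon_f(p)$ are distinct.

The function $L(\chi,s)$ has a simple zero at $s=0$ and no critical values. Ferrara \cite{Fe} attaches a $p$-adic $L$-function to it by moving the $p$-stabilization $f_\alpha$ along the eigencurve. By theorems of Bella\"iche \cite{Be} and Bella\"iche--Dimitrov \cite{BD}, the $f_\alpha$-eigenspace in the space $\mathrm{Symb}^-_{\Gamma_0}(\mathbb D_{-1})$ of overconvergent modular symbols is a line. Here $\Gamma_0=\Gamma_1(N)\cap\Gamma_0(p)$. Choose a generator $\varphi^-_{f_\alpha}$, and for an even character $\psi$ of $p$-power conductor put
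$$\mathcal L(\psi)=\int_{\Z_p^\times}\psi^{-1}(z)z^{-1}\,d\varphi^-_{f_\alpha}(\{0\}-\{\infty\})(z).$$
Ferrara's value $L_p(\chi,\alpha,\psi\omega,\eta\omega,0)$ is $\mathcal L(\psi)/\mathcal L(\eta)$ \cite[Remark 4.5]{Fe}. Let $\Fr\in G_{\Q_p}$ be an arithmetic Frobenius fixing $\mu_{p^\infty}$, and let $\delta_p=\Fr^{-1}$.

\begin{conj}[{\cite[Conjecture 4.6]{Fe}}]\label{ferrara}
Let $\psi$ and $\eta$ have orders $p^n$ and $p^m$ with $m,n\geq1$. Then
$$L_p(\chi,\alpha,\psi\omega,\eta\omega,0)=\frac{\tau(\psi^{-1})/p^{n+1}}{\tau(\eta^{-1})/p^{m+1}}\cdot\frac{\log_p(u^*_{\chi\psi,\alpha})}{\log_p(u^*_{\chi\eta,\alpha})}$$
for some $u^*_{\chi\psi,\alpha}\in\Q(\chi,\alpha,\mu_{p^{n+1}})\otimes\overline\Z^\times$ that is $(\rho\otimes\psi)^*$-isotypic and has $\delta_p$-eigenvalue $\alpha$, and some $u^*_{\chi\eta,\alpha}$ of the same kind.
\end{conj}

Here $\tau$ is the Gauss sum. The Euler factors written in \cite{Fe} equal $1$ for these characters.

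Ferrara proved the conjecture when $F$ is imaginary and $p$ splits \cite[Theorem 5.13]{Fe}. In that case the Hida family through $f_\alpha$ has CM, and Katz's $p$-adic Kronecker limit formula applies. In general the family does not have CM, and as far as we know no further case has been proved. Greenberg and Vatsal \cite{GV}, who introduced the projection to the $\alpha$-eigenspace, proved a formula of this shape for the characteristic ideal of a Selmer group. Maksoud \cite{Ma} used Coleman maps to construct measures interpolating the logarithms of Stark units, unconditionally for imaginary $F$ and $\chi$ of order prime to $p$. He proposed Ferrara's function as a candidate for such a measure. What has been missing is a comparison of the two.

For real $F$ the existence of Stark units is itself recent. Radchenko and Wheeler \cite{RW1} proved that Stark's numbers are algebraic by showing that they satisfy a finite pentagon relation. They have since announced a proof \cite{RW2} of Stark's conjecture, in the form of Conjecture \ref{stark} below. We use only the statement of \cite{RW2} and have not checked its proof, so we keep it as a visible hypothesis.

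Let $u_{\chi\psi}\in\Q(\chi\psi)\otimes\overline\Z^\times$ be the Stark element. This is the element on which $G_F$ acts by $(\chi\psi)^{-1}$ and which satisfies $\log|u_{\chi\psi}|=L'(\chi\psi,0)$. Fix $\varsigma\in G_\Q\setminus G_F$ acting trivially on $\mu_{p^\infty}$, and define
$$u_{\chi\psi,\alpha}=\pi_\alpha u_{\chi\psi},\qquad
\pi_\alpha=\begin{cases}1+\alpha^{-1}\delta_p&\text{if $p$ is inert,}\\ 1&\text{if $p$ splits and }\alpha=\chi(\p),\\ \varsigma&\text{if $p$ splits and }\beta=\chi(\p).\end{cases}$$

\begin{thm}\label{main}
If $F$ is real, assume Stark's Conjecture \ref{stark} for $F$. There is a constant $C\in\C_p^\times$ such that, for every even character $\psi$ of conductor $p^n>1$,
$$\mathcal L(\psi)=C\,\frac{\tau(\psi^{-1})}{\alpha^np^n}\log_p(u_{\chi\psi,\alpha})\neq0.$$
In particular Conjecture \ref{ferrara} holds, with $u^*_{\chi\psi,\alpha}$ equal to $u_{\chi\psi,\alpha}$ times a power of $\alpha$.
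\end{thm}

The theorem is unconditional for imaginary $F$. Together with \cite{RW2} it gives the whole conjecture. The assumption in \cite{Fe} that $p$ does not divide the order of the image of $\rho$ is not needed.

We do not deform $f_\alpha$. We show instead that the Coleman measures of Stark units satisfy Manin's two-term and three-term relations. They therefore form a modular symbol, which has the Hecke eigenvalues of $f_\alpha$ (Theorem \ref{symbol}). Sections \ref{sUnits} and \ref{sBack} contain background. In Section \ref{sSymbol} we reduce the Manin relations to congruences for logarithmic derivatives of units. In Section \ref{sImag} we obtain these congruences for imaginary $F$ from periods of weight two theta series. In Section \ref{sReal} we obtain them for real $F$ by differentiating the pentagon relation $p$-adically. Section \ref{sNum} compares the theorem with the computations in \cite{Fe}, part of which it contradicts.

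\section{Stark units for quadratic fields}\label{sUnits}

In this section we assemble the Stark units of $F$ into one distribution.

Write $\e(x)=e^{2\pi ix}$, and let $x'$ be the conjugate of $x\in F$. Put $\sg(x)=\mathrm{sign}(x')$ if $F$ is real and $\sg(x)=1$ if $F$ is imaginary. Let $U$ be the group of totally positive units, meaning all units if $F$ is imaginary. Let $\A=\A^p\times F_p$ be the finite adeles of $F$, and let $\OO_p=\OO_F\otimes\Z_p$. The Artin map $t\mapsto\sigma_t$ sends uniformizers to arithmetic Frobenius elements.

A \textbf{test function} is a locally constant $\Qb$-valued function with compact support. We put $(t\phi)(x)=\phi(tx)$ for an idele $t$, and we identify a lattice coset in $F$ with its closure in $\A$. If $\phi$ is fixed by a subgroup $U'\subset U$ of finite index, let
$$L(\phi,s)=\frac1{[U:U']}\sum_{x\in F^\times/U'}\phi(x)\,\sg(x)\,|\Nm x|^{-s}.$$
If $\phi(0)=0$ then $L(\phi,0)=0$, and hence
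\begin{equation}\label{scale}L'(a\phi,0)=\sg(a)L'(\phi,0)\qquad(a\in F^\times).\end{equation}

\begin{conj}[Stark \cite{St}]\label{stark}
Let $F$ be real and let $K\subset\R$ be a finite abelian extension of $F$ that is complex above the other infinite place. Let $\Sigma$ be a finite set of at least three places, containing the infinite and the ramified ones. Then there is a unit $u\in K$, of absolute value $1$ at the complex places, with $\zeta_\Sigma'(0,\sigma)=-\frac12\log|\sigma u|$ for all $\sigma\in\mathrm{Gal}(K/F)$.
\end{conj}

From now on we assume this when $F$ is real. Let $\mathcal U$ be the group of units of $F^{ab}$; for real $F$ we keep only those of absolute value $1$ above the other infinite place. By Dirichlet's theorem,
\begin{equation}\label{inj}u\in\Qb\otimes\mathcal U\text{ is determined by the numbers }\log|\sigma u|,\quad\sigma\in G_F.\end{equation}
Call $\phi$ \textbf{admissible} if $\phi(0)=0$ and, for imaginary $F$, if $\phi$ vanishes on both $\A^p\times0$ and $0\times F_p$. Let $\theta(z,\gb)$ be the fundamental theta function of \cite[Section 2.1]{Fe}.

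\begin{pr}\label{dist}
There is a linear map $\uu$ from admissible test functions to $\Qb\otimes\mathcal U$ with
$$\log|\uu(\phi)|=L'(\phi,0),\qquad\sigma_t\uu(\phi)=\uu(t\phi).$$
\begin{enumerate}
\item If $F$ is imaginary, then $\uu(1_{x+\gb})=-\frac1{6|U|}\otimes\theta(x,\gb)$ for admissible cosets of ideals $\gb$.
\item If $F$ is real and $\phi$ is $\Z$-valued and fixed by $\epsilon\in U\setminus\{1\}$, then
$$\St_\epsilon(\phi)=\exp\bigl(-4[U:\epsilon^\Z]L'(\phi,0)\bigr)$$
lies in $\mathcal U$, and $\sigma_t\St_\epsilon(\phi)=\St_\epsilon(t\phi)$.
\end{enumerate}
\end{pr}

\begin{proof}
By (\ref{inj}) it is enough to treat one coset $x+\gb$, or its $\epsilon$-orbit if $F$ is real. Let $\mathfrak m$ be the annihilator of $x$ in $F/\gb$. The map $y\mapsto y\mathfrak m\gb^{-1}$ expresses $L(\phi,s)$ through partial zeta functions modulo $\mathfrak m$. Replacing $\phi$ by $t\phi$ multiplies the ray classes by $\sigma_t$.

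For imaginary $F$ the claims are Kronecker's second limit formula and the reciprocity law for elliptic units \cite[Chapter II]{dS}. The number $\theta(x,\gb)\in F^{ab}$ is a unit because $\mathfrak m$ is not a prime power.

For real $F$, the number $[U:\epsilon^\Z]L'(\phi,0)$ is an integer multiple of $\zeta'(0,\sigma_1)-\zeta'(0,\sigma_2)$. The two classes are taken modulo $\mathfrak m$ times the other infinite place, and correspond to the two signs of $y'$. They coincide if this ray class field is totally real. Otherwise $\St_\epsilon(\phi)$ is a power of $\sigma_1u^2/\sigma_2u^2$, with $u$ as in Conjecture \ref{stark}.
\end{proof}

Since $\rho$ is irreducible, there is an idele $t_1$, trivial at $pN$, such that $t_0=t_1/t_1'$ has $\chi(\sigma_{t_0})\neq1$. Put
$$\Delta=2-t_0-t_0^{-1}.$$
This operator acts on test functions, and through the Artin map on $(F^{ab})^\times$. Since $t_0t_0'=1$, it kills roots of unity and commutes with $G_\Q$. Let $\Sc$ be the space of test functions on $\A^p$. For $\phi\in\Sc$, the function $\Delta\phi$ vanishes at $0$ and has integral zero.

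\section{Background for the construction of the modular symbol}\label{sBack}

\subsection{Coleman measures}

A \textbf{tower} is a sequence $w=(w_n)_{n\ge1}$ of units of $F^{ab}$ modulo roots of unity with the following property. For some finite abelian $K/F$ unramified above $p$, each $w_n$ is fixed by $G_{K(\mu_{p^n})}$ and is the norm of $w_{n+1}$. The $w_n^\Delta$ are then well defined, norm compatible units. By Coleman's theorem \cite{Co} there is a unit power series $g$ in $X-1$, with unramified coefficients, such that
$$g(\e(1/p^n))=\Fr^n(w_n^\Delta),\qquad\prod_{\zeta^p=1}g(\zeta X)=g^{\Fr}(X^p).$$
Define a measure $\Col(w)$ on $\Z_p$ by $\int X^z\,d\Col(w)=Xg'/g$. Using $\iota_p$, extend $\Col$ to the $\Qb$-span of the towers.

For $b\in\Z_p^\times$ let $[b]$ be an element of the inertia group at $p$ with cyclotomic character $b$. For a continuous function $k$ and a character $\psi$ of conductor $p^n>1$ we have
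\begin{align}
\Col([b]w)(k)&=b\,\Col(w)(k(bz)),\label{C1}\\
\int_{p\Z_p}k\,d\Col(w)&=\Col(\Fr\,w)(k(pz)),\label{C2}\\
\int_{\Z_p^\times}\psi^{-1}(z)z^{-1}\,d\Col(w)&=\frac1{\tau(\psi)}\sum_{b\bmod p^n}\psi(b)\log_p(\Fr^n[b]w_n^\Delta).\label{C3}
\end{align}
The first formula holds because $[b]w$ has series $g(X^b)$. The second is the logarithmic derivative of the norm relation. The third holds because $\int_{\Z_p^\times}X^zz^{-1}d\Col(w)=\log g(X)-p^{-1}\log g^{\Fr}(X^p)$.

\subsection{Modular symbols of weight $-1$}

Consider continuous functions on the primitive column vectors in $\Z_p^2$ that are homogeneous of degree $-1$. Let $\M$ be the space of bounded functionals on them that are defined over a finite extension of $\Q_p$. The group $\mathrm{GL}_2(\Z_p)$ acts on $\M$ by pushforward. Elements of $\M$ can be restricted to compact open subsets of $\mathbb P^1(\Q_p)$. Through the vectors $(z,1)$, those supported on $\Z_p$ are the ordinary measures on $\Z_p$.

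Write $\varphi\{r,s\}$ for $\varphi(\{r\}-\{s\})$. We use the coordinate $z$ that is the negative of the one in \cite{Fe}. A symbol $\varphi$ with values in measures on $\Z_p$ then lies in $\mathrm{Symb}_{\Gamma_0}(\mathbb D_{-1})$, with character $\varepsilon_f$, if
\begin{equation}\label{inv}\varphi\{\gamma r,\gamma s\}=\varepsilon_f(d)\,\gamma\varphi\{r,s\}\qquad\text{for }\gamma=\sm abcd\in\Gamma_0(Np).\end{equation}
For $\ell\nmid Np$,
\begin{equation}\label{Tl}(T_\ell\varphi)\{r,\infty\}(k)=\sum_{a=0}^{\ell-1}\varphi\left\{\tfrac{r+a}\ell,\infty\right\}(k(\ell z-a))+\frac{\varepsilon_f(\ell)}\ell\varphi\{\ell r,\infty\}(k(z/\ell)).\end{equation}
The operator $U_p$ is given by the sum over $a$ alone, with $\ell=p$.

\begin{lm}\label{vanish}
Let $\varphi$ be a measure-valued symbol satisfying (\ref{inv}). Suppose that $\varphi\{r,s\}|_{\mathbb B}=0$ for each residue disc $\mathbb B\subset\Z_p$ and all rational $r,s\in\mathbb B$. Then $\varphi=0$.
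\end{lm}

\begin{proof}
Let $s\notin\mathbb B$ be a cusp. The measure $\nu=\varphi\{r,s\}|_{\mathbb B}$ does not depend on $r\in\mathbb B$, so it is fixed by the stabilizer of $s$ in $\Gamma(Np)$. Choose $\gamma\in\SL_2(\Z)$ with $\gamma s=\infty$. Then $\gamma\nu$ is a bounded measure on $\Z_p$ invariant under translation by $p\Z_p$, so it is zero.
\end{proof}

\subsection{The Weil representation}

Let $\mathcal Q$ be the set of forms $Q=c\Nm$ with $c\in\Z_{(p)}^\times$, where $c>0$ if $F$ is imaginary and $c<0$ if $F$ is real. Put $B(x,y)=Q(x+y)-Q(x)-Q(y)$. We write
$$n(r)=\sm1r01,\quad m(a)=\sm a00{a^{-1}},\quad d(c)=\sm c001,\quad T=n(1),\quad S=\sm0{-1}10.$$
Let $\omega_Q$ be the Weil representation \cite{We} on $\Sc$ of $\SL_2$ over the finite adeles of $\Q$ away from $p$. It commutes with $\Delta$, and $\omega_{cQ}(g)=\omega_Q(d(c)gd(c)^{-1})$. We have $\omega_Q(m(a))\phi=\chi_F(a)|a|\,\phi(a\,\cdot)$, where $\chi_F$ is the quadratic character of $F$. We normalize $\omega_Q$ so that, for $r\in\Z_{(p)}$ and $a\in\Z_{(p)}^\times$,
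\begin{equation}\label{weil}\omega_Q(n(r))\phi=\e(-rQ)\phi,\qquad\omega_Q(m(a))\phi=\sg(a)a^{-1}\phi(a\,\cdot).\end{equation}

Let $Q$ be integral on a lattice $\Lambda\subset F$ with dual $\Lambda^\vee$. A functional on the test functions on $\A$ gives a function $h$ on $G=\Lambda^\vee/\Lambda$. The contragredient action of $\SL_2(\Z)$ on such functions is
\begin{equation}\label{finite}(Th)(u)=\e(Q(u))h(u),\qquad(Sh)(u)=\frac{\sum_{x\in G}\e(-B(x,u))h(x)}{\sum_{x\in G}\e(Q(x))}.\end{equation}
It is the tensor product of the corresponding actions for the $p$-part and the prime-to-$p$ part of $G$. For real $F$ the denominator is $\sqrt{|G|}$, by Milgram's formula.

Choose an orthogonal basis $e_1,e_2$ of $\OO_p$ with $Q(e_1)=1$. For $m\geq1$ put
$$\Lambda_m=p^m\Z_pe_1+\Z_pe_2,\qquad G_p=p^{-m}\Z/p^m\Z,\qquad H=\Z/p^m\Z\subset G_p.$$
The map $y\mapsto ye_1$ identifies $G_p$ with $\Lambda_m^\vee/\Lambda_m$, the subgroup $H$ with $\OO_p/\Lambda_m$, and $Q$ with $y^2$.

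\subsection{Differentiation along $H$}

Let $h$ be a $\C_p$-valued function on a finite union of cosets of $H$ in an abelian group. Write $h=\sum_{|j|<p^m/2}h_j$, where $h_j(x+v)=\e(jv/p^m)h_j(x)$ for $v\in H$. Define
$$\|h\|=\max_{j,x}|h_j(x)|,\qquad\partial h=\sum_jjh_j.$$
For functions of two variables we define the norm using $H\times H$. Our functions will depend on $m$. We call $h$ \textbf{bounded} if $\|h\|=O(1)$ as $m\to\infty$, and we write $h\approx k$ if $\|h-k\|=O(p^{-m})$.

The following rules are immediate, the last one for bounded $h$ and $k$:
$$\|hk\|\le\|h\|\|k\|,\quad\Bigl|p^{-m}\sum h\Bigr|\leq\|h\|,\quad\sum h\,\partial k=-\sum k\,\partial h,\quad\partial(hk)\approx h\,\partial k+k\,\partial h.$$
Let $g$ be an integral power series in $X-1$. Reducing $g$ modulo $X^{p^{2m}}-1$ shows that $g(\e(y^2))$ is bounded on $G_p$ and that
\begin{equation}\label{chain}\partial\bigl(g(\e(y^2))\bigr)\approx2a\,(Xg')(\e(y^2))\qquad\text{on }ap^{-m}+H.\end{equation}

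Let $\mathcal G$ be a Lubin--Tate group for $F_\p$, with coordinate $X$ and invariant derivation $\mathcal D$. Identify its torsion with $F_\p/p^m\OO_\p$. The inclusion $\OO_\p\subset\OO_p$ induces a surjection $\mathcal G[p^m]\to H$. Its kernel $\mathcal C$ is trivial if $p$ splits, and cyclic of order $p^m$ if $p$ is inert.

\begin{lm}\label{LT}
Let $\Psi\in\OO_{\C_p}[[X]]$, and suppose that its restriction to $\mathcal G[p^m]$ factors through $H$.
\begin{enumerate}
\item We have $\|\Psi|_H\|\leq p$.
\item There are constants $\Omega_m$, independent of $\Psi$ and with $|\Omega_m|\geq p^{-2}$ for large $m$, such that $(\mathcal D\Psi)|_H\approx\Omega_m\partial(\Psi|_H)$ whenever the series $\Psi$ is invariant under translation by $\mathcal C$.
\end{enumerate}
\end{lm}

\begin{proof}
Put $Y=\prod_{c\in\mathcal C}(X\oplus c)$. The valuation of $Y'(0)$ is at most
$$\sum_{k\geq1}\frac{p^k-p^{k-1}}{p^{2k}-p^{2k-2}}<1.$$
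By Weierstrass division, $\Psi=\sum_{i<|\mathcal C|}X^i\Psi_i(Y)$. On a coset of $\mathcal C$ where $\Psi$ is constant it therefore equals $\Psi_0(Y)$. So for (1) we may assume that $\Psi$ is a series in $Y$. For the same reason $[p^m]=P(Y)$ for a series $P$, whose zeros are the $Y(v)$ with $v\in H$.

Since $[p^m]'$ is $p^m$ times a unit, $P'$ has no zeros in the open disc. Hence $P'$ is $P'(0)$ times a unit, and $|P'(0)|\leq p^{1-m}$. By Euler's formula $\sum_v\Psi(v)/P'(Y(v))$ is integral for every $\Psi$, so $|\sum_v\Psi(v)|\leq p^{1-m}$ for every $\Psi$. By Cartier duality each character of $\mathcal G[p^m]$ is the restriction of an integral series. Multiplying $\Psi$ by these series gives (1).

Let $\xi$ be a series giving the character $\e(v/p^m)$ of $H$, and put $\Omega_m=\xi'(0)$. Then $\xi(X_1\oplus X_2)\equiv\xi(X_1)\xi(X_2)$ modulo $[p^m](X_1)$ and $[p^m](X_2)$. Differentiating gives $\mathcal D\xi\equiv\Omega_m\xi$ modulo $([p^m],p^m)$. By (1), $p\Psi\equiv\sum c_j\xi^j$ modulo $[p^m]$ with $c_j$ integral. So on $H$ the function $p\mathcal D\Psi-\Omega_m\sum jc_j\xi^j$ is $p^m$ times the restriction of an integral series, and (1) bounds its norm by $p^{1-m}$. Taking $\Psi=Y$ and evaluating at $0$ gives the lower bound for $\Omega_m$.
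\end{proof}

\section{Definition of the modular symbol and reduction of the conjecture}\label{sSymbol}

\subsection{The measures and the key congruences}

For $Q\in\mathcal Q$ and $b\in\Z_p^\times$ let $Y_{n,b}=\{x\in\OO_p:Q(x)\equiv b\bmod p^n\}$. Let $\phi\in\Sc$ be $\Z$-valued. By Proposition \ref{dist} there is a nonzero integer $d$ such that $\bigl(d\,\uu(\Delta\phi\otimes1_{Y_{n,1}})\bigr)_n$ is a tower. Applying $[b]$ replaces $Y_{n,1}$ by $Y_{n,b}$. We can therefore define, for all $\phi\in\Sc$,
$$\mu_Q(\phi)=\Col\bigl((\uu(\Delta\phi\otimes1_{Y_{n,1}}))_n\bigr).$$

Let $\gb$ be an ideal prime to $p$ on which $Q$ is integral, and let $\Sc_\gb\subset\Sc$ be the space of functions on $\gb^\vee/\gb$. These spaces are finite dimensional, are stable under $\SL_2(\Z)$, and exhaust $\Sc$. The group $\SL_2(\Z)$ acts on linear maps from $\Sc_\gb$ to functions on $G_p$ by $(g\E)(\phi)=g\bigl(\E(\omega_Q(g)^{-1}\phi)\bigr)$.

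\begin{pr}\label{key}
Fix $Q$ and $\gb$. For all sufficiently divisible $m$ there are linear maps $\E_m$ from $\Sc_\gb$ to $\C_p$-valued functions on $G_p$ such that
\begin{enumerate}
\item[(i)] $(1+S)\E_m\approx0$ and $(1+ST-T^{-1})\E_m\approx0$;
\item[(ii)] $\E_m(\phi)(y)\approx a\int\e(y^2)^z\,d\mu_Q(\phi)(z)$ on $ap^{-m}+H$, uniformly for $a\in\Z_p^\times$.
\end{enumerate}
\end{pr}

This is proved in Sections \ref{sImag} and \ref{sReal}, for an arbitrary embedding $\iota_p$. Both proofs use the following form of (ii). Let $\mathcal T\subset\OO_p^\times$ be the group of elements of norm one, and let $\mathcal T_m=\mathcal T\cap(1+p^m\OO_p)$. For a generator $y$ of $G_p$ we have
\begin{equation}\label{Yy}Y(y):=\{x\in p^{-m}\OO_p:Q(x)\in y^2+\Z_p\}=\coprod_{t\in\mathcal T/\mathcal T_m}t(ye_1+\Lambda_m).\end{equation}
Indeed, $\mathcal T/\mathcal T_m$ acts simply transitively on $Y(y)$ modulo $\OO_p$, and $Y(y)\cap(ye_1+\OO_p)=ye_1+\Lambda_m$.

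Let $\phi$ be $\Z$-valued and let $g$ be the Coleman series of the tower above. Take $m$ so divisible that the scalar $p^m$ fixes $\phi$ and $\Fr^m$ fixes $K$. Then (\ref{scale}) gives
\begin{equation}\label{gy}g(\e(y^2))=w^\Delta\quad\text{for any unit $w\in F^{ab}$ representing }d\,\uu(\Delta\phi\otimes1_{Y(y)}).\end{equation}
By (\ref{chain}), condition (ii) says that on the generators of $G_p$
\begin{equation}\label{iiprime}2d\,\E_m(\phi)\approx\partial\bigl(g(\e(y^2))\bigr)/g(\e(y^2)).\end{equation}

\subsection{The Manin relations}

Let $\SL_2(\Z_{(p)})$ act on $\mathrm{Hom}(\Sc,\M)$ by $(g\nu)(\phi)=g\bigl(\nu(\omega_Q(g)^{-1}\phi)\bigr)$. Define $\tilde\mu_Q\in\mathrm{Hom}(\Sc,\M)$ to be $\mu_Q$ on $\Z_p$, and $-S\mu_Q$ on the residue disc of $\infty$.

\begin{pr}\label{manin}
There is an $\SL_2(\Z_{(p)})$-equivariant modular symbol $\Xi_Q$, with values in $\mathrm{Hom}(\Sc,\M)$, such that $\Xi_Q\{0,\infty\}=\tilde\mu_Q$.
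\end{pr}

\begin{proof}
We first show that
\begin{equation}\label{rel}(1+S)\tilde\mu_Q=0,\qquad(1+ST-T^{-1})\tilde\mu_Q=0.\end{equation}
For a function $h$ on $G_p$ and a primitive column vector $\vv=(b,a)$, consider the Zak transform
$$Z_h(\vv)=p^{-m}\sum_{v\in H}h(ap^{-m}+v)\,\e(-2bvp^{-m}-abp^{-2m}).$$
Then $|Z_h(\vv)|\leq\|h\|$. Substituting (\ref{finite}) gives $Z_{gh}(g\vv)=Z_h(\vv)$ for $g=S,T$.

For primitive $\mathbf w$, put $W_\vv(\mathbf w)=t\,\e(t\det(\mathbf w,\vv)p^{-2m})$ if $\vv\equiv t\mathbf w\bmod p^m$ for some $t$, and $W_\vv(\mathbf w)=0$ otherwise. Here we take $t$ to be the ratio of the second coordinates if $a$ is a unit, and of the first coordinates if not. The function $W_\vv$ is homogeneous of degree $-1$, and $W_{g\vv}(g\mathbf w)\equiv W_\vv(\mathbf w)\bmod p^m$ for $g\in\SL_2(\Z_p)$.

If $a$ is a unit, then $W_\vv(z,1)$ is $a$ times the Zak transform of $\e(y^2)^z$ at $\vv$. So Proposition \ref{key}(ii) gives
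$$Z_{\E_m(\phi)}(\vv)=\int W_\vv\,d\tilde\mu_Q(\phi)+O(p^{-m})$$
when $a$ is a unit. Since $\E_m\approx-S\E_m$, the definition of $\tilde\mu_Q$ extends this to all primitive $\vv$.

Let $\nu$ be the value at $\phi$ of either left side in (\ref{rel}). Part (i) and equivariance now give $\int W_\vv\,d\nu=O(p^{-m})$, uniformly in $\vv$. Sum over $\vv=(b,1)$ with $b$ modulo $p^m$, using the weights $\e(bp^{-2m})$. This gives
$$\int_{\Z_p}\e(p^{-2m})^z\,d\nu=O(p^{-m})$$
for infinitely many $m$. By Weierstrass preparation, a nonzero bounded power series is bounded away from zero at the roots of unity of large $p$-power order. Hence $\nu|_{\Z_p}=0$. The same argument applies to $S\nu$, and (\ref{rel}) follows.

By (\ref{scale}), (\ref{C1}) and (\ref{weil}), we have $m(a)\mu_Q=\mu_Q$ for $a\in\Z_{(p)}^\times$. Hence $m(a)\tilde\mu_Q=\tilde\mu_Q$.

Let $c\in\Z_{(p)}^\times$ be positive, and put $\nu(\phi)=c\,d(c)\tilde\mu_{cQ}(\phi)$. By (\ref{C1}), $\nu$ agrees with $\tilde\mu_Q$ on $\Z_p$. Relation (\ref{rel}) for $cQ$ shows that $d(c)Sd(c)^{-1}=m(c)S$ acts on $\nu$ by $-1$, as it does on $\tilde\mu_Q$. So $\nu=\tilde\mu_Q$, and the second relation for $cQ$ becomes
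\begin{equation}\label{tri}\bigl(1+m(c)Sn(c)-n(-c)\bigr)\tilde\mu_Q=0.\end{equation}

Pairs of cusps that are distinct modulo $p$ form one orbit under $\SL_2(\Z_{(p)})$. We may thus define $\Xi_Q\{g0,g\infty\}=g\tilde\mu_Q$, and this is antisymmetric. Equation (\ref{tri}) is additivity for the triple $(-c,0,\infty)$. Up to order, every triple of cusps that are distinct modulo $p$ is equivalent to one of these.

For arbitrary $r,s$ put $\Xi_Q\{r,s\}=\Xi_Q\{r,t\}+\Xi_Q\{t,s\}$, with $t$ incongruent to both. Two incongruent choices of $t$ give the same value. Two congruent choices can be compared with a third, because $\mathbb P^1(\mathbb F_p)$ has at least four points. For the same reason one $t$ serves for any three cusps, so $\Xi_Q$ is additive.
\end{proof}

\subsection{Hecke eigenvalues}

Write $\chi(x\OO_F)=\chi_{\mathfrak f}(x)\sg(x)$, where $\chi_{\mathfrak f}$ is a character modulo $\mathfrak f$, extended by zero. For an ideal $\ga$ prime to $pN$ put
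$$Q_\ga=\pm\Nm/\Nm\ga\in\mathcal Q,\qquad\phi_\ga=\chi(\ga)^{-1}\chi_{\mathfrak f}1_\ga\in\Sc.$$
Let $\mathcal H$ be the space of test functions on $\widehat\Z$ that vanish on $p\widehat\Z$. The group $G_\Q$ acts on $\mathcal H$ by $(\sigma h)(n)=h(\kappa(\sigma)^{-1}n)$, where $\kappa$ is the cyclotomic character. With $\ga$ running over representatives of the narrow ideal classes, define
$$\uu_f(h)=\sum_\ga\uu\bigl((\Delta\phi_\ga\otimes1_{\OO_p})\cdot h\circ Q_\ga\bigr).$$
Let $L(h,s)=\sum_{n\geq1}a_nh(n)n^{-s}$, with $h(n)+h(-n)$ in place of $h(n)$ if $F$ is real. Up to a constant this is $\sum_\ga\Nm\ga^sL((\phi_\ga\otimes1_{\OO_p})\cdot h\circ Q_\ga,s)$, so it vanishes at $s=0$.

An idele $t$ that is trivial at $pN$ and has ideal $\gc$ sends $\phi_\ga\cdot h\circ Q_\ga$ to $\chi(\gc)^{-1}\phi_{\ga/\gc}\cdot(\sigma_th)\circ Q_{\ga/\gc}$. Hence there is an algebraic constant $c_0\neq0$ with
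\begin{equation}\label{logf}\log|\sigma\uu_f(h)|=c_0\,\chi(\sigma)^{-1}L'(\sigma h,0)\qquad(\sigma\in G_F).\end{equation}
By (\ref{inj}) it follows that $\sigma\uu_f(h)=\chi(\sigma)^{-1}\uu_f(\sigma h)$.

Let $V$ be the space of $\rho^*$, and let $v_\chi\neq0$ be a vector on which $G_F$ acts by $\chi^{-1}$. Frobenius reciprocity gives a $G_\Q$-equivariant map
$$\UU:V\otimes\mathcal H\longrightarrow\Qb\otimes\OO_{F^{ab}}^\times,\qquad\UU(v_\chi\otimes h)=\uu_f(h).$$
Extend functions in $\mathcal H$ by zero outside $\widehat\Z$. For $\ell\nmid Np$ we have
\begin{equation}\label{heckeU}a_\ell\UU(v\otimes h)=\UU(v\otimes h(\cdot/\ell))+\varepsilon_f(\ell)\UU(v\otimes h(\ell\,\cdot)).\end{equation}
For $v=v_\chi$ this follows from $a_\ell a_n=a_{\ell n}+\varepsilon_f(\ell)a_{n/\ell}$, (\ref{logf}) and (\ref{inj}). For general $v$ it follows by equivariance.

For $r\in\Z_{(p)}$ put $h_r(n)=\e(rn)$ and
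$$\mu_r^v=\Col\bigl((\UU(v\otimes h_r1_{1+p^n\Z_p}))_n\bigr).$$

\begin{thm}\label{symbol}
For each $v\in V$ there is a unique measure-valued symbol $\varphi_v$ satisfying (\ref{inv}) such that
$$\varphi_v\{r,\infty\}(k)=\mu_r^v(k(z+r))\qquad\text{for all }r\in\Z_{(p)}.$$
It satisfies $T_\ell\varphi_v=a_\ell\varphi_v$ for $\ell\nmid Np$, and $U_p\varphi_v=\varphi_{\delta_pv}$.
\end{thm}

\begin{proof}
Uniqueness follows from Lemma \ref{vanish}.

Let $\gamma=\sm abcd\in\Gamma_0(N)$. The form $Q_\ga$ is integral on the support of $\phi_\ga$, and $NQ_\ga$ is integral on the support of its Fourier transform. At primes dividing $N$ we write $\gamma=\sm10{c/a}1m(a)n(b/a)$, and both unipotent factors fix $\phi_\ga$. At the other primes $\phi_\ga$ is the indicator function of a self-dual lattice. Therefore $\omega_{Q_\ga}(\gamma)\phi_\ga=\varepsilon_f(a)\phi_\ga$. It follows that the restriction to $\Z_p$ of $\sum_\ga\Xi_{Q_\ga}(\phi_\ga)$ satisfies (\ref{inv}). Since $\Xi_Q\{r,\infty\}=n(r)\tilde\mu_Q$, this symbol is $\varphi_{v_\chi}$.

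Now repeat the construction with the embedding $\iota_p\circ\varsigma$ and the test functions $\varsigma^{-1}\circ\phi_\ga$. Relative to $\iota_p$, this applies $\varsigma$ to the units and to the values of $h_r$, and leaves $\phi_\ga$ unchanged. Since $\varsigma\circ h_r=\varsigma^{-1}h_r$, the result is $\varphi_{\varsigma v_\chi}$. The vectors $v_\chi$ and $\varsigma v_\chi$ span $V$, so every $\varphi_v$ exists.

Apply (\ref{heckeU}) to $h=h_r1_{1+p^n\Z_p}$, for which
$$h(\cdot/\ell)=\frac1\ell\sum_ah_{(r+a)/\ell}1_{\ell+p^n\Z_p},\qquad h(\ell\,\cdot)=h_{\ell r}1_{\ell^{-1}+p^n\Z_p}.$$
With (\ref{C1}) this gives
$$a_\ell\mu_r^v(k)=\sum_a\mu^v_{(r+a)/\ell}(k(\ell z))+\frac{\varepsilon_f(\ell)}\ell\mu^v_{\ell r}(k(z/\ell)).$$
By (\ref{Tl}), the symbol $(T_\ell-a_\ell)\varphi_v$ vanishes on $\{r,\infty\}$ for all $r\in\Z_{(p)}$. It is zero by Lemma \ref{vanish}.

Finally let $r\in\mathbb B=-a+p\Z_p$, and put $r_1=(r+a)/p$. Then $\Fr\,h_r=h_{r_1}$, so (\ref{C2}) gives
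$$\varphi_{\delta_pv}\{r,\infty\}(1_{\mathbb B}k)=\mu^v_{r_1}(k(pz+r))=(U_p\varphi_v)\{r,\infty\}(1_{\mathbb B}k).$$
Lemma \ref{vanish} shows that $U_p\varphi_v=\varphi_{\delta_pv}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, given Proposition \ref{key}]
The vector $v=\pi_\alpha v_\chi$ is nonzero, and $\delta_pv=\alpha v$. So $\varphi_v$ has the Hecke eigenvalues of $f_\alpha$.

View $\psi$ as an element of $\mathcal H$. By (\ref{logf}), $\UU(v\otimes\psi)$ is a nonzero constant, independent of $\psi$, times $u_{\chi\psi,\alpha}$. The operator $\Delta$ acts on this element by $2-\chi(\sigma_{t_0})-\chi(\sigma_{t_0})^{-1}\neq0$, and $\Fr$ acts by $\alpha^{-1}$. Since $\tau(\psi)\tau(\psi^{-1})=p^n$, formula (\ref{C3}) gives
$$\int_{\Z_p^\times}\psi^{-1}(z)z^{-1}\,d\varphi_v\{0,\infty\}=c_1\frac{\tau(\psi^{-1})}{\alpha^np^n}\log_p(u_{\chi\psi,\alpha})$$
with $c_1\neq0$ independent of $\psi$.

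Since $L'(\chi\psi,0)\neq0$ and $\rho$ is irreducible, $u_{\chi\psi,\alpha}\neq0$. Its logarithm is nonzero by the Baker--Brumer theorem \cite{Br}. The integrand is odd, so the integral depends only on the minus part $\varphi_v^-$. Thus $\varphi_v^-$ is a nonzero element of the $f_\alpha$-eigenspace, which is spanned by $\varphi^-_{f_\alpha}$.
\end{proof}

\section{Proof of the conjecture when $F$ is imaginary quadratic}\label{sImag}

In this section we prove Proposition \ref{key} for imaginary $F$. Choose an ideal $\gb_1$ such that $\Sc_{\gb_1}$ contains $t_0^i\Sc_\gb$ for $|i|\leq2$. Give $A=\C/\gb_1$ a model over $\Qb$ with good reduction at $\iota_p$ and N\'eron differential $\Omega_\infty dz$. Its formal group is a Lubin--Tate group, which we take as $\mathcal G$. The element $v\in\OO_\p/p^m$ corresponds to the point $p^{-m}v$.

For a test function $\phi$ on $\A$, define by analytic continuation
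$$E(\phi)=\Omega_\infty^{-1}\sum_{x\in F^\times}\phi(x)\,\bar x\,|x|^{-2s}\Big|_{s=1}.$$
Up to a constant this is the integral from $0$ to $i\infty$ of Hecke's weight two cusp form $\sum\phi(x)\bar xq^{Q(x)}$. The vector of these forms, indexed by $\Lambda^\vee/\Lambda$, transforms under $\SL_2(\Z)$ by (\ref{finite}). So $gE$ is the integral from $g0$ to $g\infty$. Cauchy's theorem gives
$$(1+S)E=0,\qquad(1+ST-T^{-1})E=0.$$
Fix representatives $t$ of $\mathcal T/\mathcal T_m$, and define
$$\E_m(\phi)(y)=-\frac{p^m}{|U|\,\Omega_m}\sum_tt_\p\,E\bigl(\Delta^2\phi\otimes1_{t(ye_1+\Lambda_m)}\bigr).$$
These values of $E$ are algebraic by (\ref{dlog}) below. Each $t$ is an isometry, so (i) holds exactly.

It remains to prove (\ref{iiprime}). If $\phi_1\in\Sc_{\gb_1}$ is $\Z$-valued with $\phi_1(0)=0$, and the divisor $\sum_x\phi_1(x)(-x)$ on $A$ is principal, let $\Theta_{\phi_1}$ be the function with this divisor and value $1$ at the origin. After replacing $\phi$ by a multiple, this applies to $\Delta\phi$ and $\Delta^2\phi$.

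At torsion points $z$ of $p$-power order, $\Theta_{\phi_1}(z)^{12}$ is a constant times $\prod_x\theta(z+x,\gb_1)^{\phi_1(x)}$, up to roots of unity. The logarithmic derivative is an Eisenstein--Kronecker series \cite[Chapter II]{dS}:
\begin{equation}\label{dlog}\mathcal D\log\Theta_{\phi_1}(z)=E(\phi_1\otimes1_{z+\OO_p})=p^mE(\phi_1\otimes1_{p^mz+p^m\OO_p}).\end{equation}
The second equality uses that the scalar $p^m$ fixes $\phi_1$. Since $t_0$ is trivial at $p$, the main theorem of complex multiplication gives $\sigma_{t_0}\Theta_{\Delta\phi}(z)=\Theta_{t_0\Delta\phi}(z)$, and likewise for $t_0^{-1}$.

Take $d=-6|U|$ and fix a generator $y$ of $G_p$. Put
$$\Psi(X)=\prod_t\ \prod_{x\in(ye_1+\Lambda_m)/p^m\OO_p}\Theta_{\Delta^2\phi}\bigl(p^{-m}tx+[t_\p]X\bigr)^{12}.$$
The zeros and poles of $\Theta_{\Delta^2\phi}$ are nonzero torsion points of order prime to $p$, so $\Psi$ is a unit power series. It is invariant under $\mathcal C$. By Proposition \ref{dist}, (\ref{Yy}) and (\ref{gy}), its restriction to $H$ is a constant times $v\mapsto g(\e((y+v)^2))$. By (\ref{dlog}),
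$$(\mathcal D\Psi/\Psi)(v)=2d\,\Omega_m\,\E_m(\phi)(y+v).$$
Lemma \ref{LT} now gives (\ref{iiprime}). This proves Proposition \ref{key}, and so Theorem \ref{main}, for imaginary $F$.\qed

\section{Proof of the conjecture when $F$ is real quadratic}\label{sReal}

For real $F$ there is no elliptic function to differentiate. We apply $\partial$ to the finite quantum dilogarithm instead.

\subsection{The finite quantum dilogarithm}

Let $\Lambda\subset F$ be a lattice, and let $\epsilon>1$ be an element of $U$ preserving $\Lambda$. After scaling by a positive rational number, $\Lambda=\Z\tau+\Z$ with $\tau>\tau'$. Write $\epsilon\tau=a\tau+b$ and $\epsilon=c\tau+d$, and put $\gamma=\sm abcd$. Then $c>0$. The modular quantum dilogarithm is
\begin{equation}\label{Phi}\Phi(z,n)=\frac{(\e(z+n\tau);\e(\tau))_\infty}{(\e(z/(c\tau+d));\e(\gamma\tau))_\infty}\qquad(z\in\C,\ n\in\Z),\end{equation}
continued from the upper half plane to our real $\tau$. It is denoted $\Phi_{\gamma,n,0}(z;\tau)$ in \cite{RW1}.

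Let $G_\epsilon=(\epsilon-1)^{-1}\Lambda/\Lambda$, a group of order $(\epsilon^{1/2}-\epsilon^{-1/2})^2$. For a nonzero class $x$ put $\Phi_\epsilon(x+\Lambda)=\Phi(x,n)$, where $(\epsilon^{-1}-1)x\in n\tau+\Z$. Define
$$D^\pm_\epsilon(x)=\mu_\epsilon\Phi_\epsilon(x+\Lambda)\quad(x\neq0),\qquad D_\epsilon^\pm(0)=\epsilon^{\pm1/2},$$
where the root of unity $\mu_\epsilon$ is the eta multiplier of $\gamma$. Away from $0$ we omit the sign.

Put $x\wedge y=(xy'-x'y)/(\tau-\tau')$. The group $G_\epsilon$ has the perfect symmetric pairing $\langle x;y\rangle=\e(y\wedge(\epsilon-1)x)$. It also has an even function $\langle x\rangle$, with values in roots of unity, such that $\langle x+y\rangle=\langle x\rangle\langle y\rangle\langle x;y\rangle$. We write $\int_G$ for $|G|^{-1/2}\sum_G$.

\begin{thm}[{\cite[Theorems 1 and 2]{RW1}}]
The values of $D^\pm=D_\epsilon^\pm$ are algebraic, and
\begin{align}
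D^+(x)D^-(-x)&=\langle x\rangle^{-1},\label{D1}\\
\int_{G_\epsilon}\langle x;u\rangle D^+(x)\,dx&=\frac{\mu_\epsilon}{D^-(u)},\label{D2}\\
\int_{G_\epsilon}\langle x;u\rangle\frac{D^+(x)}{D^-(x+v)}\,dx&=\frac{D^+(u+v)}{D^-(u)D^-(v)}\qquad\text{for }(u,v)\neq(0,0).\label{D3}
\end{align}
\end{thm}

We need three more facts; see \cite[Section 2]{RW1} and \cite[Theorem 1.1 and Section 4]{Ko}.
\begin{enumerate}
\item The cocycle relation gives $\mu_{\epsilon^k}=\mu_\epsilon^k$ and $D^\pm_{\epsilon^k}=(D^\pm_\epsilon)^k$ on $G_\epsilon$. It also shows that $D^\pm_{\epsilon^k}$ is invariant under $\epsilon$.
\item Let $\Lambda'\subset\Lambda$, and suppose that $\epsilon$ fixes each coset of $\Lambda'$ in $x+\Lambda\neq\Lambda$. Then $\Phi_\epsilon(x+\Lambda)$ is the product of the values of $\Phi_\epsilon$ on these cosets. This is the corresponding factorization of the products in (\ref{Phi}).
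\item For $x\neq0$ we have $\overline{D_\epsilon(x)}=D_\epsilon(-x)^{-1}$, and Shintani's limit formula reads
\begin{equation}\label{KLF}\St_\epsilon(1_{x+\Lambda})=|D_\epsilon(x)|^8=\bigl(D_\epsilon(x)/D_\epsilon(-x)\bigr)^4=D_\epsilon(x)^8\langle x\rangle^4.\end{equation}
The case of a general lattice follows from that of an ideal by (1) and (2).
\end{enumerate}
By (\ref{KLF}) and Proposition \ref{dist}, all values of $D_\epsilon^\pm$ are units.

\subsection{An identity relating $\epsilon$ and $\epsilon^2$}

Write $G_1\subset G_2$ and $D_1,D_2$ for the objects attached to $\epsilon$ and $\epsilon^2$. Put
\begin{equation}\label{Qeps}Q(x)=x\wedge\epsilon x=-c\,\Nm x,\qquad q(x)=\e(Q(x)),\qquad[x,u]=\e(B(x,u)).\end{equation}
Then $G_2=\Lambda^\vee/\Lambda$ and $[x,u]=\langle x;\epsilon u\rangle$ on $G_2$.

The next identity is a twisted form of the cubic relation in \cite{RW1}, and we prove it by the contour method of that paper. Closely related identities, for $\gamma$ of odd trace, are proved in \cite{GRW}.

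\begin{pr}\label{twist}
For all $x\in G_2$,
$$\int_{G_1}\frac{D_2^+(x+t)}{D_1^-(t)}\,dt=q(x)D_2^+(x)+\mu_\epsilon\epsilon^{1/2}.$$
\end{pr}

\begin{proof}
The function $\Phi$ is meromorphic on the group $\mathbb X=(\C\times\Z)/\Z(\epsilon,-c)$. On $\mathbb X$ we have the homomorphisms
$$X=\e(z+n\tau),\qquad\tilde X=\e(z/\epsilon),\qquad\zeta=cz+n\epsilon,$$
and the symmetric bicharacter $\Theta((z,n),(w,l))=\e(czw/\epsilon+nw+lz+nl\tau)$. In this proof let $A=(0,1)$ and $B=(\epsilon\tau,-a)$. Then
$$\zeta(A)=\epsilon,\quad\zeta(B)=-1,\quad\tilde X(A)=X(B)=1,\quad\Theta(A,\cdot)=X,\quad\Theta(B,\cdot)=\tilde X^{-1}.$$
By \cite[Section 2.2]{RW1},
$$\Phi(t+A)=\Phi(t)/(1-X),\qquad\Phi(t+B)=(1-\tilde X)\Phi(t).$$
The poles of $\Phi$ have $\zeta\in[\epsilon,\infty)$ and its zeros have $\zeta\in(-\infty,-1]$. We have $\Phi\to1$ exponentially as $\mathrm{Im}\,\zeta\to+\infty$. In closed sectors of the lower half plane, $|\Phi|=|\e(-\zeta^2/2c\epsilon)|e^{O(|\zeta|)}$.

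Call $t=(z,n)$ \emph{fixed} if $X=\tilde X$. The map $t\mapsto z$ identifies the fixed points modulo $A+B$ with $G_1$. At a fixed point, $\mu_\epsilon\Phi(t)$ is $D_1^+(z)$ if $\zeta(t)\leq0$ and $D_1^-(z)$ if $\zeta(t)>0$. For the zero class this follows from $\mu_\epsilon\Phi(0)=\epsilon^{1/2}$ and the difference equations.

Choose $\zeta_0>1$ that is not the value of $\zeta$ at a fixed point. We integrate $dz$, in all components of $\mathbb X$, along the path on which $\zeta$ goes from $e^{-i\pi/4}\infty$ to $\zeta_0$ and then to $\zeta_0+i\infty$. Let $x_1,x_2\in\mathbb X$ have $\zeta(x_i)$ real and less than $-\zeta_0-2\epsilon$. Put $X_i=X(x_i)$, $\tilde X_i=\tilde X(x_i)$, and
$$R(t)=\frac{\Phi(t+x_1)\Phi(t+x_2)}{\Phi(t)},\qquad R_0(t)=\frac{\Phi(t+x_1+A)\Phi(t+x_2+A)}{\Phi(t+B)}.$$
Both decay like a Gaussian at the lower end of the path. Shifting the path by $A$, $B$ or $A+B$ crosses none of their poles. With $P(Y)=(1-X_1Y)(1-X_2Y)$ and $\tilde P(Y)=(1-\tilde X_1Y)(1-\tilde X_2Y)$ we have
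\begin{equation}\label{shifts}
\begin{gathered}R(t)=R_0P(X)(1-\tilde X),\qquad R(t+A)=R_0(1-X)(1-\tilde X),\\R(t+A+B)=R_0(1-X)\tilde P(\tilde X).\end{gathered}
\end{equation}

Let $I(x_1,x_2)=\int X\tilde XR_0$. Shifting $\int\tilde XP(X)R_0$ by $A$ gives $\int\tilde X(P(X)-1+X)R_0=0$, that is,
$$X_1X_2\int X^2\tilde XR_0=(X_1+X_2-1)I.$$
Replacing $x_1$ by $x_1-A$ multiplies $R_0$ by $1-X_1X$. Hence $I(x_1-A,x_2)=(1-X_1)X_2^{-1}I$. Shifting $\int X(1-\tilde X)R_0$ by $B$ gives in the same way $I(x_1+B,x_2)=(1-\tilde X_1)\tilde X_2^{-1}I$.

The function $\Theta(x_1,x_2)\Phi(x_1+A)\Phi(x_2+A)$ satisfies the same equations. So the ratio of the two is meromorphic and invariant under $A$ and $B$ in each variable. The group $\Z A+\Z B$ meets every component of $\mathbb X$ and is not discrete, so the ratio is constant. Thus $P(1)I$ is a constant times $\Theta(x_1,x_2)\Phi(x_1)\Phi(x_2)$.

Now suppose that $P=\tilde P$. Then (\ref{shifts}) gives
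$$\frac X{X-\tilde X}\bigl(R(t+A+B)-R(t)\bigr)=R(t+A)-R(t)-P(1)X\tilde XR_0.$$
The factor $X/(X-\tilde X)$ is invariant under $A+B$ and decays at the upper end of the path. Its poles are the fixed points, and all have the same residue. The integral of $R(t+A)-R(t)$ is independent of $x_1,x_2$, because $R\to1$ at the upper end. The residue theorem gives constants $C_1,C_2$, independent of $x_1,x_2$, with
\begin{equation}\label{master}\int_{G_1}\mu_\epsilon R(t)\,dt=C_1\Theta(x_1,x_2)\mu_\epsilon^2\Phi(x_1)\Phi(x_2)+C_2.\end{equation}
Here $t$ runs over the fixed points with $\zeta_0<\zeta(t)<\zeta_0+\epsilon-1$.

To find the constants, let $x_1$ be a fixed point above $x\in G_1$, and let $x_2$ be a negative multiple of $A+B$. Then $\Theta(x_1,x_2)=1$. By (\ref{D2}), equation (\ref{master}) becomes
$$\epsilon^{1/2}D_1^+(x)+\mu_\epsilon\epsilon^{1/2}=C_1\epsilon^{1/2}D_1^+(x)+C_2.$$
The residue above is $1/(2\pi i(1-\epsilon^{-1}))$ and $\int(R(t+A)-R(t))=\epsilon$, so $C_2=\mu_\epsilon\epsilon^{1/2}$. Hence $C_1=1$.

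Finally let $x$ represent a class in $G_2$. Attach to it the pair $x_1=(x,n)$, $x_2=(x/\epsilon,0)$, where $(\epsilon^{-2}-1)x\in n\tau+\Z$. Explicitly, $n=-c(x/\epsilon+\epsilon x')$. Then $X_1=\tilde X_2$ and $X_2=\tilde X_1$, so $P=\tilde P$. Moreover
$$\Theta(x_1,x_2)=\e(cx^2/\epsilon^2+nx/\epsilon)=q(x).$$
Since $\zeta(x_1)=-c\epsilon^2x'$ and $\zeta(x_2)=cx/\epsilon$, we can choose the representative so that both are very negative.

If $x\notin G_1$, the cocycle relation gives $\mu_\epsilon^2\Phi(x_1)\Phi(x_2)=D_2(x)$. For a fixed point $t=(z,l)$, the pair $(t+x_1,t+x_2)$ differs from the pair attached to $x+z$ by a multiple of $(A,B)$. Such a shift changes neither the product of the two values of $\Phi$ nor $\Theta$. So (\ref{master}) is the stated identity. If $x\in G_1$, take instead $x_1=x_2$ to be a fixed point above $x$.
\end{proof}

\subsection{Boundedness}

In this subsection we assume that $\Lambda\otimes\Z_p=\Lambda_m$ and that $\epsilon-1\in p^m\OO_p^\times$. Then $(\epsilon-1)\Lambda_m=(\epsilon-\epsilon^{-1})\Lambda_m=p^m\sqrt{d_F}\,\Lambda_m$, and $\sqrt{d_F}$ exchanges $\Z_pe_1$ and $\Z_pe_2$. So the $p$-part of $G_\epsilon$ is the cyclic group $G_p$.

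Stark's conjecture controls only the eighth power of $D_\epsilon$. The following lemma controls the root. Let $\mathfrak m$ be the maximal ideal of $\OO_{\C_p}$.

\begin{lm}\label{sign}
If the $p$-part of $x\in G_\epsilon$ is not in $H$, then $D_\epsilon$ is constant modulo $\mathfrak m$ on $x+H$.
\end{lm}

\begin{proof}
We first treat the subgroup of order $p$, for any lattice and unit such that the $p$-part of $G_\epsilon$ is cyclic of order $n=p^{2j}>1$. Let $h$ be the restriction of $D^+$ or $1/D^-$ to a coset of this $p$-part, and put $P(X)=\sum_{i<n}h(i)X^i$. Invert the Fourier transform in (\ref{D2}) on the prime-to-$p$ part. Since all values of $D^\pm$ are units, we find that $p^j$ divides $P(\xi)$ for all $\xi\in\mu_n$.

Let $\xi$ be primitive, and expand $P$ in the Newton basis $\prod_{i<k}(X-\xi^i)$. The $k$th coefficient is a divided difference, with denominator dividing $(\xi;\xi)_k=\prod_{i=1}^k(1-\xi^i)$. The square of $(\xi;\xi)_{(n-1)/2}$ is $n$ times a unit, so the coefficients with $k<(n-1)/2$ lie in $\mathfrak m$. Thus $P$ modulo $\mathfrak m$ is divisible by $(X-1)^{(n-1)/2}$, and hence by $(X^{n/p}-1)^{(p-1)/2}$.

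This means that on each coset of the subgroup of order $p$, the reduction of $h$ is a polynomial function of degree at most $(p-1)/2$. On a coset not containing $0$, the polynomials for $D$ and $1/D$ have a product of degree less than $p$ that equals $1$ on $\mathbb F_p$. So both are constant.

We now pass to $H$ by varying the lattice at $p$, keeping $x+\Lambda$ fixed away from $p$. Let $Y$ be a lattice coset in $F_p$ not containing $0$. The resulting coset in $F$ is fixed by $\epsilon^{p^k}$ for large $k$. Let $\lambda(Y)\in\overline{\mathbb F}_p^\times$ be the $p^k$th root of the reduction of its value under $\Phi_{\epsilon^{p^k}}$. By facts (1) and (2), $\lambda$ is independent of $k$ and multiplicative on disjoint unions.

Consider the lattices
$$M=p^{-r}(\Z_pe+p^j\OO_p),\qquad M^+=p^{-r}(\Z_pe+p^{j-1}\OO_p),$$
where $j>r\geq0$ and $e\equiv e_2\bmod p$. None of them contains $x$, since $x\notin\Q_pe+\OO_p$. Put $\theta(M)=\lambda(x+M^+)/\lambda(x+M)^p$.

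If $r\geq m$, apply the first part to $M$ and $\epsilon^{p^{j-m}}$. The relevant $p$-group is cyclic of order $p^{2j}$, it contains $x$, and its subgroup of order $p$ is $M^+/M$. Hence $\theta(M)=1$.

In general, the lattices strictly between $M$ and $p^{-1}M$ are $M^+$ and $p$ lattices $M_i$ with parameters $(j+1,r+1)$ and $M_i^+=p^{-1}M$. Counting lines in $p^{-1}M/M$ gives
$$1_{M^+}+\sum_i1_{M_i}=1_{p^{-1}M}+p\,1_M.$$
Therefore $\theta(M)^p=\prod_i\theta(M_i)$. Descending induction on $r$ gives $\theta(M)=1$ for all $M$. Taking $M=\Lambda_1,\dots,\Lambda_m$, we obtain $\lambda(x+\Lambda_m)^{p^m}=\lambda(x+\OO_p)$. The right side depends only on $x+H$.
\end{proof}

\begin{pr}\label{bound}
The functions $D_\epsilon^\pm$ and $1/D_\epsilon^\pm$ on $G_\epsilon$ have norm at most $p$.
\end{pr}

\begin{proof}
First let the $p$-part of $x$ lie outside $H$. Choose an ideal $\gc\subset\Lambda$ with $\gc\otimes\Z_p=p^m\OO_p$, and split $x+\Lambda$ into $\epsilon$-orbits of cosets $x_i+\gc$, of lengths $k_i$. Each $v\in\OO_\p/p^m$ is fixed by $\epsilon$, so
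$$\St_\epsilon(1_{x+v+\Lambda})=\prod_i\St_{\epsilon^{k_i}}(1_{x_i+v+\gc}).$$
The $\p$-component of $x_i$ is not integral. Hence $x_i+v+\gc=t(x_i+\gc)$ with $t=1+v/x_{i,\p}\in\OO_\p^\times$.

View $x_{i,\p}$ as a torsion point $P_i$ of $\mathcal G$. By Proposition \ref{dist} and Lubin--Tate theory, the unit $\St_{\epsilon^{k_i}}(1_{x_i+\gc})$ lies in $\Q_p^{ur}(P_i)$. So it equals $\Psi_i(P_i)$ for a unit power series $\Psi_i$ with unramified coefficients. Applying $\sigma_t^{-1}$, which sends $P_i$ to $[t]P_i=P_i\oplus v$, gives
$$\St_{\epsilon^{k_i}}(1_{x_i+v+\gc})=\Psi_i(P_i\oplus v).$$
The function $v\mapsto\langle x+v\rangle$ is a constant times a character of $H$, up to sign. So (\ref{KLF}) shows that $D_\epsilon(x+v)^8$ is the restriction of a unit power series $\Psi$. By Lemma \ref{sign}, $D_\epsilon(x+v)$ is the restriction of the integral series $D_\epsilon(x)(\Psi/\Psi(0))^{1/8}$. Lemma \ref{LT} bounds its norm by $p$. By (\ref{D1}) the same bound holds for $1/D_\epsilon$ on these cosets.

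Now let the $p$-part of $x$ lie in $H$. By Fourier inversion in (\ref{D2}), the component $(D^+)_j(x)$ with $j\neq0$ is an integral combination of components of $1/D^-$ on cosets of the first kind. So it has absolute value at most $p$. The same holds for $j=0$, because the sum of all the components is the unit $D^+(x)$.

Finally, $D^+-D^-=\sqrt{|G_\epsilon|}\,1_{\{0\}}$ has norm $1$, and (\ref{D1}) gives the bound for the reciprocals.
\end{proof}

\subsection{Differentiating the pentagon relation}

Keep the assumptions of the last subsection. They hold for $\epsilon^2$ as well. On $G_2$ put
$$E=\partial D_2^-/D_2^-,\qquad\E(x)=E(x)+E(-x).$$

\begin{pr}\label{diff}
On $G_2\setminus G_p$, each of $(1+S)\E$ and $(1+ST-T^{-1})\E$ is $\approx$ a constant function.
\end{pr}

\begin{proof}
Let $u\in G_2\setminus G_p$, $w=-u$ and $v\in H$. By Proposition \ref{bound}, all the functions of $(u,v)$ below are bounded, so the Leibniz rule applies. The $c_i$ denote quantities independent of $u$ and $v$. Since $D_2$ is invariant under $\epsilon$, we may use the kernel $[x,u]$ in (\ref{D2}), and also in (\ref{D3}) when the shift lies in $G_1$.

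Apply $\partial$ in the variable $v$ to (\ref{D3}), and set $v=0$. We have $D_2^+/D_2^-=1$ away from $0$, and $1/D_2^-(0)=\epsilon\approx1$. This gives
$$-\int_{G_2}[x,u]E(x)\,dx\approx E(u)+c_1.$$
Adding the same formula for $-u$ proves the first claim.

For the second claim consider
$$K(u,v)=\int_{G_2}[x,u]\,q(x)\frac{D_2^+(x)}{D_2^-(x+v)}\,dx.$$
Replace $qD_2^+$ using Proposition \ref{twist}, and evaluate the sums over $x$ by (\ref{D3}) and (\ref{D2}). After the substitution $t\mapsto t+v$ we get
$$K(u,v)=[v,w]\left(\int_{G_1}\frac{[t,w]\,D_2^+(u-t)}{D_2^-(u)D_2^-(-t)D_1^-(t+v)}\,dt-c_2D_2(w)\right).$$
Apply (\ref{D1}) to the three factors $D_2$ in the integrand, and use $D_2^+=(D_1^+)^2$ on $G_1$. The Gaussians cancel $[t,w]$, and we obtain the exact identity
\begin{equation}\label{K}K(u,v)=[v,w]\,D_2(w)\left(\int_{G_1}\frac{D_1^+(t)^2}{D_2^-(w+t)D_1^-(t+v)}\,dt-c_2\right).\end{equation}

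Put $\delta=D_1^+-D_1^-=\sqrt{|G_1|}\,1_{\{0\}}$ and
$$J(w)=\int_{G_1}\frac{D_1^+(t)}{D_2^-(w+t)}\,dt.$$
From the definition, $K(u,0)=q(u)^{-1}+\epsilon$. Also $(D_1^+)^2/D_1^-=D_1^++\epsilon\delta$. So (\ref{K}) at $v=0$ gives
\begin{equation}\label{J}J(w)=\frac1{q(w)D_2(w)}+c_2.\end{equation}

Now apply $\partial$ to (\ref{K}) in the variable $v$, at $v=0$. Since $(D_1^+/D_1^-)^2-1$ is a bounded multiple of $\delta$,
$$(D_1^+)^2\,\partial(1/D_1^-)\approx-(D_1^+/D_1^-)^2\,\partial D_1^-=-\partial D_1^++\partial\delta+c_3\delta.$$
By summation by parts, the derivative of the integral in (\ref{K}) is $\approx\partial J-\partial(1/D_2)+c_3/D_2$, evaluated at $w$.

Let $\ell(w)$ be the derivative of $v\mapsto[v,w]$ at $0$. Then $\ell$ is odd and $\partial q=\ell q$. Using (\ref{J}), the derivative of the right side of (\ref{K}) is $\approx$
$$\ell\,(q^{-1}+\epsilon)-q^{-1}(\ell+E)+E+c_3=(1-q^{-1})E+\epsilon\ell+c_3,$$
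evaluated at $w$. Differentiating the definition of $K$ as well, we conclude that
$$-\int_{G_2}[x,u]\,q(x)E(x)\,dx\approx(1-q(u)^{-1})E(-u)-\epsilon\ell(u)+c_4.$$
Adding the same formula for $-u$ removes $\ell$ and gives $-ST\E\approx(1-T^{-1})\E+2c_4$.
\end{proof}

\subsection{Proof of the conjecture in this case}

We now prove Proposition \ref{key}. Choose an ideal $\gb_1$ with $\Delta^2\Sc_\gb\subset\Sc_{\gb_1}$. Then $Q=-k\Nm/\Nm\gb_1$ for a positive integer $k$ prime to $p$. Choose $\epsilon_0>1$ in $U$ that fixes $\Sc_\gb$ and is congruent to $1$ modulo $pkd_F$. It topologically generates $\mathcal T_{m_0}$ for some $m_0\geq1$. For $m\geq m_0$ put
$$\epsilon=\epsilon_0^{p^{m-m_0}},\qquad\epsilon-\epsilon^{-1}=n\sqrt{d_F}.$$
Then $k\mid n$, the power $p^m$ exactly divides $n$, and $\epsilon\in\Z+n\OO_F$.

Let $t$ run over representatives of $\mathcal T/\mathcal T_{m_0}$. For each $t$ choose a sublattice $\Lambda_{(t)}\subset\gb_1$ of index $n/k$ whose completion at $p$ is $t\Lambda_m$. It is stable under $\epsilon$, because $\epsilon$ is a scalar modulo $n$. The choice of index makes the form (\ref{Qeps}) for $(\Lambda_{(t)},\epsilon)$ equal to $Q$. So the preceding subsections apply, with the basis $te_1,te_2$.

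Let $D_{2,t}$ and $\E_t$ be the resulting functions. Write the elements of $G_2$ as $(x,y)$, with $x$ in the prime-to-$p$ part and $y\in G_p$. With $d=-4[U:\epsilon_0^{2\Z}]$, define
$$\E_m(\phi)(y)=\frac2d\sum_t\sum_x\Delta^2\phi(x)\,\E_t(x,y).$$
The function $\Delta^2\phi$ vanishes at $0$ and has sum zero, and $\Delta$ commutes with $\omega_Q$. So Proposition \ref{diff} gives (i).

Let $\phi$ be $\Z$-valued and let $y$ generate $G_p$. By (\ref{gy}), $g(\e(y^2))=\St_{\epsilon_0^2}(\Delta^2\phi\otimes1_{Y(y)})$. Our elements $t$ represent the orbits of $\epsilon_0^2$ on the cosets in (\ref{Yy}), and each stabilizer is generated by $\epsilon^2$. Hence (\ref{KLF}) gives
$$g(\e(y^2))=\prod_t\prod_x\left(\frac{D_{2,t}(x,y)}{D_{2,t}(-x,-y)}\right)^{4\Delta^2\phi(x)}.$$
The number of $t$ is independent of $m$, but the number of $x$ is not. For fixed $t$, however, the proof of Proposition \ref{bound} shows that on $y+H$ each factor and its reciprocal come from integral power series. By Lemma \ref{LT}, every partial product over $x$ then has norm at most $p$. So the Leibniz rule applies with an error $O(p^{-m})$ that does not depend on the number of factors. Taking logarithmic derivatives gives (\ref{iiprime}).

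This proves Proposition \ref{key}, and so Theorem \ref{main}, for real $F$.\qed

\section{Comparison with the numerical evidence}\label{sNum}

Theorem \ref{main} explains the agreement found in \cite[Section 6]{Fe} for $\Q(\sqrt{17})$, and for $\Q(\sqrt{-23})$ and $\Q(\sqrt{-31})$ with $\alpha=-1$. For the last two fields with $\alpha=1$, the values reported there do not agree, which led Ferrara to doubt that elliptic units are the right ones. Theorem \ref{main} says that they are. The following check, independent of our proof, indicates that the error is in the tabulated logarithms.

Let $F=\Q(\sqrt{-23})$ and $p=5$, and let $\chi$ be a cubic class group character. By the corollary in the introduction of \cite{Ma}, the numbers $\tau(\psi)^{-1}\log_5(u_{\chi\psi,1})$ are the values of an integral measure of total mass $2(1-\frac15)\log_5(u_{\chi,1})$. Up to a $5$-adic unit, $\log_5(u_{\chi,1})$ is the logarithm of the root $r\in\Z_5$ of $x^3-x-1$. We have $r\equiv22$ and $r^4\equiv6$ modulo $25$, so the total mass is a unit.

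The ratio of the values of this measure at $\psi^i$ and $\psi^j$ must therefore be $1$ modulo the maximal ideal. The six $L$-values listed in \cite[Section 6.2]{Fe} have this property. The six listed ratios of logarithms are congruent to $j/i$ instead. We have not rerun the computation.

\begin{thebibliography}{99}

\bibitem{Be} J.~Bella\"iche, Critical $p$-adic $L$-functions, \emph{Invent. Math.} 189 (2012), 1--60.

\bibitem{BD} J.~Bella\"iche and M.~Dimitrov, On the eigencurve at classical weight 1 points, \emph{Duke Math. J.} 165 (2016), 245--266.

\bibitem{Br} A.~Brumer, On the units of algebraic number fields, \emph{Mathematika} 14 (1967), 121--124.

\bibitem{Co} R.~Coleman, Division values in local fields, \emph{Invent. Math.} 53 (1979), 91--116.

\bibitem{dS} E.~de Shalit, \emph{Iwasawa theory of elliptic curves with complex multiplication}, Academic Press, 1987.

\bibitem{Fe} J.~Ferrara, A $p$-adic Stark conjecture in the rank one setting, arXiv:1904.10561.

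\bibitem{GRW} S.~Garoufalidis, D.~Radchenko and C.~Wheeler, Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles, arXiv:2611.12257.

\bibitem{GV} R.~Greenberg and V.~Vatsal, Iwasawa theory for Artin representations I, \emph{Adv. Stud. Pure Math.} 86 (2020).

\bibitem{Ko} G.~Kopp, The Shintani--Faddeev modular cocycle: Stark units from $q$-Pochhammer ratios, arXiv:2411.06763.

\bibitem{Ma} A.~Maksoud, On generalized Iwasawa main conjectures and $p$-adic Stark conjectures for Artin motives, arXiv:2103.06864.

\bibitem{RW1} D.~Radchenko and C.~Wheeler, Real quadratic fields and finite quantum dilogarithms I, arXiv:2609.21892.

\bibitem{RW2} D.~Radchenko and C.~Wheeler, announced proof of the rank one abelian Stark conjecture for real quadratic fields, 2026. Quoted as reported in \cite[Section 1.2]{GRW} and \cite[Section 1]{Zh}.

\bibitem{St} H.~Stark, $L$-functions at $s=1$. IV. First derivatives at $s=0$, \emph{Adv. Math.} 35 (1980), 197--235.

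\bibitem{We} A.~Weil, Sur certains groupes d'op\'erateurs unitaires, \emph{Acta Math.} 111 (1964), 143--211.

\bibitem{Zh} R.~Zhang, Stark units and cyclotomic Iwasawa theory over complex cubic fields, arXiv:2611.33349.

\end{thebibliography}

\end{document}
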